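\documentclass{amsart}
\usepackage{amsmath,amssymb,geometry}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ep}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\op}{\operatorname{op}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\pv}{\mathrm{p.v.}\!}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\title[The quantum Lorentz model with magnetic field]{Derivation of a Boltzmann equation with memory from the quantum Lorentz model with magnetic field}
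\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a quantum particle in the plane, subject to a uniform magnetic field and to a Gaussian random potential, in the weak coupling limit with Larmor radius comparable to the mean free path. We prove that, for arbitrary initial data, the Wigner function converges in mean square to the solution of a generalized Boltzmann equation, with memory terms at the multiples of the cyclotron period. The linear Boltzmann equation holds during the first period and fails afterwards. The error is a power of the scaling parameter, up to a number of periods which is an inverse power of it. On these longer time scales we show that the position converges to a mixture of Gaussians, whose diffusion coefficients exhibit the Shubnikov--de Haas oscillations predicted by the self-consistent Born approximation. This contrasts with the classical model of Marcozzi and Nota, in which weak coupling destroys the memory.
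\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A point particle of unit mass and charge moves in the plane through a static random medium, in a uniform magnetic field of intensity $B$ normal to the plane. In classical mechanics it obeys
\begin{equation}\label{newton}
\dot x=v,\qquad \dot v=Bv^\perp-\nabla V_\ep(x),
\end{equation}
where $v^\perp=(v_2,-v_1)$ and $V_\ep$ is a random potential with correlation length $\ep$. Without the medium every orbit is a circle, covered in the cyclotron period $T_L=2\pi/B$. The field thus drives the particle back to places it has already visited, and one asks whether a Markovian kinetic equation can still emerge as $\ep\to0$.

The classical answer depends on the scaling. For hard disks in the Boltzmann--Grad limit it is negative. Bobylev, Maa\o, Hansen and Hauge \cite{BMHH} found a generalized Boltzmann equation with delays at the multiples of $T_L$. This equation was derived rigorously in \cite{NSS}, and the diffusive regime was studied in \cite{LT,NNS}. For soft obstacles of height $\ep^\alpha$ and density $\ep^{-1-2\alpha}$, with $0<\alpha<1/8$, the answer is positive: Marcozzi and Nota \cite{MN} obtained the linear Landau equation with a magnetic transport term. In their model the collision rate diverges, so that a Larmor circle is completed without collisions only with probability $\exp(-c\,\ep^{-2\alpha})$.

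Magnetotransport is measured on electrons, and the counterpart of \eqref{newton} in the weak coupling scaling $\alpha=1/2$ is the Schr\"odinger equation
\begin{equation}\label{schr}
i\ep\,\partial_t\psi=H_\ep\psi,\qquad
H_\ep=\tfrac12\big(-i\ep\nabla+\tfrac B2x^\perp\big)^2+\sqrt\ep\,V(x/\ep).
\end{equation}
For $B=0$ the limit is the linear Boltzmann equation. This was proved by Spohn \cite{Sp} for short times and by Erd\H os and Yau \cite{EY} for all times; for convergence in higher mean see \cite{Ch}. Times longer than the kinetic one, and with them the heat equation, were reached in \cite{ESY} and more recently in \cite{He,BDH}. For the random Landau Hamiltonian there are deep results on localization and delocalization at fixed field, see \cite{GKS}. To our knowledge, however, no kinetic equation has been derived from \eqref{schr} with $B\ne0$.

A rough argument shows that the conclusion of \cite{MN} should not carry over. The free propagator at time $T_L$ equals $-1$, so that every wave packet is exactly reconstructed after one period. Moreover the total collision rate $\nu$, given by the Born approximation, stays finite. A fraction
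\[
\PP_{T_L}\simeq e^{-\nu T_L}
\]
of the wave therefore completes an orbit unscattered, and then meets the same potential with the same phases. As a consequence the nested recollisions, which are negligible in \cite{EY}, contribute at leading order. Physicists sum them by the self-consistent Born approximation of Ando and Uemura \cite{AU,An}, which is the basis of the theory of Shubnikov--de Haas oscillations. Its validity for high Landau levels was argued in \cite{RS}, and Vavilov and Aleiner \cite{VA} used it to obtain, formally, a kinetic equation with delays.

In this paper we derive such an equation from \eqref{schr}. The form of the limit is due to the works just quoted; our contribution is the proof. The result holds for every initial wave function, for typical realizations of the potential, and up to times $\ep^{-\kappa}$. We then pass to the diffusive scale. There the memory does not merely renormalize the diffusion coefficient: even at fixed speed, the heat equation is replaced by a superposition of heat equations.

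We do not expand in collision histories. Following the strategy of Black, Drogin and Hern\'andez \cite{BDH} for the Anderson model, we use Gaussian integration by parts to obtain self-consistent equations for resolvents, and the noncommutative Khintchine inequality for a priori bounds. The error terms all contain two crossing contractions, and they play the role of the pathological configurations of the classical theory. We control them by an inequality of Tropp \cite{Tr} and of Bandeira, Boedihardjo and van Handel \cite{BBvH}, applied with weights adapted to the Landau levels and in norms which are uniform in the volume. The self-consistent equations are then solved explicitly. Their solution involves the law of the free unitary Brownian motion, computed by Biane \cite{Bi}.

The paper is organized as follows. Section \ref{s:model} contains the assumptions and the two theorems. In Section \ref{s:proofs} we deduce them from two propositions, which are proved in Sections \ref{s:lap} and \ref{s:cont}. The pathological terms are estimated in Section \ref{s:path}. Two appendices collect the facts we need on the memory coefficients and on the Landau levels.

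\section{The model and main results}\label{s:model}

\subsection{The kinetic limit}
Fix $B>0$. We set $\Pi=-i\ep\nabla+\frac B2x^\perp$ and $H_0=\frac12|\Pi|^2$. On the potential we assume:
\begin{itemize}
\item[$A1)$] $V$ is a real, centred, stationary Gaussian field on $\R^2$, with covariance
\[
\EE[V(x)V(0)]=R(x)=\int\hat R(q)e^{iq\cdot x}\,dq;
\]
\item[$A2)$] $R$ is a radial Schwartz function and $\hat R(0)>0$.
\end{itemize}
Almost surely $H_\ep$ is essentially self-adjoint on $C_c^\infty(\R^2)$, see \cite{HLMW}. We write $U(t)=e^{-itH_\ep/\ep}$ and $\psi(t)=U(t)\psi_0$, where $\psi_0$ is a deterministic unit vector which may depend on $\ep$.

For a function $a(x,v)$ of position and velocity, $\Op(a)$ is the Weyl quantization, with Planck constant $\ep$, of $(x,p)\mapsto a(x,p+\frac B2x^\perp)$. The Wigner function $f_\ep(t)$ is the random distribution defined by
\[
\int a\,f_\ep(t)=\langle\psi(t),\Op(a)\psi(t)\rangle .
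\]
We test it on the class $\mathcal D$ of functions $a(x,v)=\int e^{ik\cdot x}\hat a(k,v)\,dk$ with $\hat a\in C_c^\infty(\R^2\times(\R^2\setminus\{0\}))$.

Let $\mathcal R(\vartheta)$ be the rotation by $\vartheta$. The transport and collision operators are
\[
\T=v\cdot\nabla_x+Bv^\perp\cdot\nabla_v,\qquad
\LL f(v)=2\pi\int_{-\pi}^{\pi}\hat R\big(v-\mathcal R(\vartheta)v\big)\big\{f(\mathcal R(\vartheta)v)-f(v)\big\}\,d\vartheta .
\]
The total collision rate and the transport rate are
\[
\nu=2\pi\int_{-\pi}^{\pi}\hat R\big(v-\mathcal R(\vartheta)v\big)\,d\vartheta,\qquad
\nu_1=2\pi\int_{-\pi}^{\pi}\hat R\big(v-\mathcal R(\vartheta)v\big)(1-\cos\vartheta)\,d\vartheta .
\]
They are functions of the energy $|v|^2/2$, and so are the memory coefficients
\begin{equation}\label{gj}
g_0=1,\qquad g_j=\frac1j\,e^{-j\nu T_L/2}\,L^{(1)}_{j-1}(j\nu T_L)\quad(j\ge1),
\end{equation}
where $L_n^{(1)}$ is the Laguerre polynomial. The limit equation involves a function $F(t,t')$ of $(x,v)$, defined for $t,t'\ge0$ with $t-t'\in T_L\mathbb Z$:
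\begin{equation}\label{GBE}
\left\{\begin{aligned}
&(\partial_t+\partial_{t'}+\T)F(t,t')=\LL F(t,t')+\sum_{j=1}^{[t/T_L]}g_j\,\LL F(t-jT_L,t')+\sum_{j=1}^{[t'/T_L]}g_j\,\LL F(t,t'-jT_L),\\
&F(jT_L,0)=F(0,jT_L)=g_jf_0,\qquad j\ge0 .
\end{aligned}\right.
\end{equation}
Period by period, this is a linear Boltzmann equation with a known source. Hence it has a unique solution which is continuous along each line $t-t'=\mathrm{const}$, also when $f_0$ is a finite measure. We put $f(t)=F(t,t)$. We denote by $\Pc_ta$ the value at $(t,t)$ of the solution of the adjoint problem, in which $\T$ is replaced by $-\T$ and $f_0$ by $a$. We shall see that $\Pc_t$ maps $\mathcal D$ into itself and that $\int a\,f(t)=\int(\Pc_ta)f_0$.

\begin{theorem}\label{th1}
There is an absolute constant $\kappa>0$ with the following property. Under assumptions $A1)$--$A2)$, for every $a\in\mathcal D$ there is $C$ such that
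\begin{equation}\label{main}
\EE\,\Big|\int a\,f_\ep(t)-\int(\Pc_ta)\,f_\ep(0)\Big|^2\le C\ep^\kappa
\end{equation}
for all $\ep\in(0,1]$, all unit vectors $\psi_0$ and all $0\le t\le\ep^{-\kappa}$.

In particular, suppose that $f_\ep(0)$ converges on $\mathcal D$ to a finite measure $f_0$. Then, for every $t\ge0$ and $a\in\mathcal D$, $\int a\,f_\ep(t)\to\int a\,f(t)$ in mean square, where $f(t)=F(t,t)$ and $F$ solves \eqref{GBE}.
\end{theorem}

\begin{remark}
For $t\le T_L$ the sums in \eqref{GBE} are empty, and $f$ solves the linear Boltzmann equation with magnetic transport. Since $g_1^2=e^{-\nu T_L}$, just after one period we have, for smooth data,
\[
f(T_L+t)=e^{(T_L+t)(\LL-\T)}f_0+2t\,e^{-\nu T_L}\LL f_0+O(t^2).
\]
Thus the Boltzmann equation fails whenever $\LL f_0\ne0$. Each $g_j$ with $j\ge1$ vanishes as $\nu T_L\to\infty$, which is the situation of \cite{MN}.
\end{remark}

\subsection{The diffusive limit}
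Define, for $|\zeta|<1$ and for almost every $\theta$,
\begin{equation}\label{gamma}
\gamma(\zeta)=1+2\sum_{j\ge1}g_j\zeta^j,\qquad \varrho(\theta)=\lim_{r\uparrow1}\Re\gamma(re^{i\theta}).
\end{equation}
By Lemma \ref{lA}, at each energy $\varrho$ is a bounded probability density with respect to $d\theta/2\pi$. We set
\begin{equation}\label{D}
D(v,\theta)=\frac{|v|^2}{2}\,\frac{\nu_1\varrho(\theta)}{B^2+\nu_1^2\varrho(\theta)^2}.
\end{equation}
We now take an initial state which is fixed on the microscopic scale:
\begin{itemize}
\item[$B1)$] $\psi_0(x)=\ep^{-1}\varphi(x/\ep)$, where $\varphi\in L^2(\R^2)$ is a unit vector with unitary Fourier transform $\hat\varphi$.
\end{itemize}

\begin{theorem}\label{th2}
There is an absolute constant $\kappa'>0$ with the following property. Assume $A1)$, $A2)$, $B1)$, and let $\lambda=\lambda(\ep)\to\infty$ with $\lambda\le\ep^{-\kappa'}$. Then, for every $\tau>0$ and every bounded continuous $J$,
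\begin{equation}\label{diff}
\int J(x/\lambda)\,|\psi(x,\lambda^2\tau)|^2dx\;\longrightarrow\;
\int dv\,|\hat\varphi(v)|^2\int_{-\pi}^{\pi}\frac{d\theta}{2\pi}\,\varrho(\theta)\,\big(e^{\tau D(v,\theta)\Delta}J\big)(0)
\end{equation}
in mean square as $\ep\to0$.
\end{theorem}

\begin{remark}
The linear Boltzmann equation would give \eqref{D} with $\varrho\equiv1$, that is, the Drude formula. In Lemma \ref{l:one}, $\theta$ appears as the position of the energy between two consecutive Landau levels, and $\varrho$ as the density of states. The dependence of $D$ on $\theta$ is the Shubnikov--de Haas effect, in the form found in \cite{An,VA}. The function $\varrho$ is also the spectral density of the free unitary Brownian motion at time $\nu T_L$, and it is continuous \cite{Bi}. It is not constant, because $g_1\ne0$. Hence the limit in \eqref{diff} is not Gaussian even at fixed speed.
\end{remark}

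We have not optimized $\kappa$ and $\kappa'$. The theorems say nothing about the limit $t\to\infty$ at fixed $\ep$, where localization is expected at most energies.

\section{Proofs}\label{s:proofs}

We use freely the standard Weyl calculus \cite{Zw}: the Calder\'on--Vaillancourt theorem, the rule $\Op(a)\Op(a')=\Op(aa')+O(\ep)$, and the trace formula. Each constant depends on finitely many seminorms of the symbols. Since $H_0$ is quadratic, $\frac i\ep[H_0,\Op(a)]=\Op(\T a)$ exactly.

\subsection{Proof of Theorem \ref{th1}}\label{s:p1}
By superposition it suffices to treat
\[
A=\Op\big(e^{ik\cdot x}c(v)\big),
\]
uniformly for $k$ in a bounded set and $c$ in a bounded subset of $C_c^\infty(\R^2\setminus\{0\})$. All such $c$ are supported in a fixed annulus. We write $\Pc_t(e^{ik\cdot x}c)=e^{ik\cdot x}c_t$.

We first solve the limit equation. For $|\zeta_1|,|\zeta_2|<1$ let
\[
\Gamma=\tfrac12\big(\gamma(\zeta_1)+\gamma(\zeta_2)\big),\qquad
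\GG=ik\cdot v+Bv^\perp\cdot\nabla_v+\Gamma\LL ,
\]
and denote Taylor coefficients by $[\zeta_1^j\zeta_2^l]$.

\begin{proposition}\label{p:sol}
We have
\begin{equation}\label{sol}
c_t=\sum_{j=0}^{[t/T_L]}[\zeta_1^j\zeta_2^j]\;\Gamma\,e^{(t-jT_L)\GG}c .
\end{equation}
Every derivative of $c_t$ and of $\partial_tc_t$ in $(k,v)$ is bounded by $C(1+t)^{C_0}$, where $C_0$ depends only on the order of the derivative. For $\Re s>0$,
\begin{equation}\label{lap}
\hat c(s):=\int_0^\infty e^{-st}c_t\,dt=\int_{-\pi}^{\pi}\frac{d\theta}{2\pi}\,\Gamma\,(s-\GG)^{-1}c,\qquad
\zeta_1=e^{-sT_L/2-i\theta},\quad\zeta_2=e^{-sT_L/2+i\theta}.
\end{equation}
\end{proposition}

\begin{proof}
Let $e^{ik\cdot x}F$ solve the adjoint problem. For $0\le t\le T_L$ form the power series
\[
\mathbf F(t)=\sum_{j,l\ge0}\zeta_1^j\zeta_2^l\,F(t+jT_L,t+lT_L).
\]
The problem is equivalent to $\partial_t\mathbf F=\GG\mathbf F$ and $\mathbf F(0)=\zeta_1\zeta_2\mathbf F(T_L)+\Gamma c$. Hence $\mathbf F(t)=e^{t\GG}(1-\zeta_1\zeta_2e^{T_L\GG})^{-1}\Gamma c$, and \eqref{sol} follows. The same formula with $\T$ reversed holds for $f(t)$, which gives the duality stated before Theorem \ref{th1}.

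On each circle $|v|=r$ the operator $\LL$ is self-adjoint and nonpositive, the transport part of $\GG$ is skew-adjoint, and $\Re\Gamma>0$ by Lemma \ref{lA}. So $e^{t\GG}$ is a contraction of $L^2(S^1)$. In polar coordinates, the iterated commutators of $\GG$ with the derivatives in $r$, in the angle and in $k$ are bounded operators. By Lemma \ref{lA} their norms are bounded by powers of $(1-\max|\zeta_i|)^{-1}$. Duhamel's formula and the Sobolev inequality give
\begin{equation}\label{semi}
\|\partial^\alpha_{k,v}\,e^{t\GG}c\|_\infty\le C\Big(\frac{1+t}{1-\max|\zeta_i|}\Big)^{C_\alpha}.
\end{equation}
Cauchy's estimate on $|\zeta_i|=1-(2+t)^{-1}$ yields the bounds on $c_t$ and $\partial_tc_t$. Finally, the Laplace transform of \eqref{sol} is $\sum_je^{-sjT_L}[\zeta_1^j\zeta_2^j]\,\Gamma(s-\GG)^{-1}c$, which is \eqref{lap}.
\end{proof}

We next compare the Laplace transforms of the two evolutions. Let
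\[
K=\ep^{-\kappa_0},
\]
where $\kappa_0>0$ is a small absolute constant, and assume that $\ep$ is small. We write $X\lesssim Y$ if $X\le C'K^CY$, where the exponent $C$ is absolute and does not depend on $\kappa_0$. We write $O_*(Y)$ for a quantity whose modulus or operator norm is $\lesssim Y$. Powers of $\log(1/\ep)$ are absorbed in this notation. We take $\kappa_0$ so small that the finitely many powers $K^C$ which occur are at most $\ep^{-1/100}$.

For deterministic unit vectors $\phi,\psi$ put
\[
\mathcal E(t)=\big\langle\phi,\big[U(t)^*AU(t)-\Op(e^{ik\cdot x}c_t)\big]\psi\big\rangle .
\]

\begin{proposition}\label{p:lap}
Let $s\in\mathbb C$ satisfy $\Re s=2\eta$ with $K^{-1}\le\eta\le1$, and $|\Im s|\le K$. Then
\[
\Big\|\int_0^\infty e^{-st}\mathcal E(t)\,dt\Big\|_{L^2(\PP)}\lesssim\ep^{1/32}.
\]
\end{proposition}

This is proved in Section \ref{s:lap}. To invert the transform we need continuity in time. Fix $\chi_0\in C_c^\infty(0,\infty)$, with values in $[0,1]$, equal to $1$ near the energies of the annulus. Fix also $\chi$ of the same kind, equal to $1$ near $\supp\chi_0$, and a compact interval $I\subset(0,\infty)$ containing $\supp\chi$.

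\begin{proposition}\label{p:cont}
For $t\ge0$ and $0\le t'\le K^{-1}$,
\begin{align}
\EE\big\|\big(U(t')^*AU(t')-A\big)U(t)\psi\big\|^2&\le CK^{-1/2},\label{cont}\\
\EE\big\|A\big(1-\chi_0(H_\ep)\big)U(t)\psi\big\|^2&\le C\ep^{2/3}.\label{encut}
\end{align}
\end{proposition}

The proof is in Section \ref{s:cont}. Granting these two statements, let $d(t)=e^{-2\eta t}\mathcal E(t)$ for $t\ge0$ and $d(t)=0$ for $t<0$. Note that $\mathcal E(0)=0$. By Propositions \ref{p:sol} and \ref{p:cont} there is an absolute $C_0\ge1$ such that
\[
\|d(t)-d(t')\|_{L^2(\PP)}\le C\eta^{-C_0}K^{-1/4}\big(1+K|t-t'|\big)\qquad(t,t'\in\R).
\]
Let $\Xi$ be a Schwartz function of integral one whose Fourier transform is supported in $[-1,1]$. Convolution with $K\,\Xi(K\,\cdot)$ changes $d$ by at most $C\eta^{-C_0}K^{-1/4}$ in $L^2(\PP)$. By Fourier inversion and Proposition \ref{p:lap}, the convolution has norm $\lesssim\ep^{1/32}$. Choosing $\eta=K^{-1/(8C_0)}$ we find
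\begin{equation}\label{mode}
\|\mathcal E(t)\|_{L^2(\PP)}\le CK^{-1/8}\qquad\text{for }0\le t\le\eta^{-1}.
\end{equation}
This proves \eqref{main} with $\kappa=\kappa_0/(8C_0)$. The last assertion of the theorem follows because $\Pc_ta\in\mathcal D$. \qed

\subsection{Proof of Theorem \ref{th2}}
The limit equation is not Markovian, but it inherits a positivity property from the quantum dynamics.

\begin{lemma}\label{l:pos}
The operators $\Pc_t$ extend to contractions of $L^2(\R^4)$. For $b\in L^2(\R^4)$, $s>0$, $t\ge0$ and $0\le t'\le1/s$,
\begin{equation}\label{equi}
\|\Pc_{t+t'}b-\Pc_tb\|^2\le C\Big(\|b\|^2-s\,\Re\int_0^\infty e^{-su}\langle b,\Pc_ub\rangle\,du\Big),
\end{equation}
with an absolute constant $C$.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_n\in\mathcal D$ and $A_j=\Op(a_j)$. The trace norm of $A_j$ is $O(\ep^{-2})$. By \eqref{mode}, $\EE[U(t)^*A_jU(t)]-\Op(\Pc_ta_j)\to0$ in operator norm. Set $\Pc_{-t}=\Pc_t^*$. With $\|\cdot\|_2$ the Hilbert--Schmidt norm, the trace formula gives
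\[
0\le(2\pi\ep)^2\,\EE\Big\|\sum_jU(t_j)^*A_jU(t_j)\Big\|_2^2\longrightarrow\sum_{i,j}\langle a_i,\Pc_{t_j-t_i}a_j\rangle .
\]
Thus $\Pc_t$ is a positive definite function with $\Pc_0=1$. By the dilation theorem of Naimark and Sz.-Nagy, it is the compression of a strongly continuous unitary group. Let $\mu$ be the spectral measure of $b$ for this group. The left side of \eqref{equi} is at most $2\int(1-\cos\omega t')\,d\mu(\omega)$, and the bracket on the right equals $\int\omega^2(s^2+\omega^2)^{-1}d\mu(\omega)$.
\end{proof}

Let $\Pc^\lambda_\tau$ act on functions $b(k,v)$ by applying, for each $k$, the map $c\mapsto c_{\lambda^2\tau}$ with wave vector $k/\lambda$. By Fourier transform and dilation it is unitarily equivalent to $\Pc_{\lambda^2\tau}$.

\begin{proposition}\label{p:diff}
Let $b\in C_c^\infty(\R^2\times(\R^2\setminus\{0\}))$ be radial in $v$. For every $\tau\ge0$, as $\lambda\to\infty$,
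\[
\Pc^\lambda_\tau b\rightharpoonup b\int_{-\pi}^{\pi}\frac{d\theta}{2\pi}\,\varrho(\theta)\,e^{-\tau D(v,\theta)|k|^2}\qquad\text{weakly in }L^2(dk\,dv).
\]
\end{proposition}

\begin{proof}
Fix $s>0$, $k$ and $|v|$, and use \eqref{lap} at the point $s\lambda^{-2}$. Then $\zeta_1=\bar\zeta_2$, so $\Gamma=\Re\gamma(\zeta_2)$ is positive, bounded, and tends to $\varrho(\theta)$ for almost every $\theta$. Put $y=\lambda^{-2}(s\lambda^{-2}-\GG)^{-1}1$, so that $\|y\|\le1/s$ for the normalized measure on the circle. Write $y=y_0+y'$, with $y_0$ the angular mean.

The operator $\GG_0=Bv^\perp\cdot\nabla_v+\Gamma\LL$ is diagonal in the angular harmonics. On functions of mean zero its eigenvalues have imaginary part at least $B$ in modulus, and on the first harmonics they are $\pm iB-\Gamma\nu_1$. The mean zero part of the equation for $y$ gives first $y'=O(\lambda^{-1})$, and then
\[
y'=i\lambda^{-1}y_0\,(-\GG_0)^{-1}(k\cdot v)+O(\lambda^{-2}).
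\]
The mean of the equation reads $sy_0-i\lambda\,\mathrm{mean}\big((k\cdot v)y'\big)=1$. Therefore
\[
\Big(s+\frac{|k|^2|v|^2}{2}\,\frac{\Gamma\nu_1}{B^2+\Gamma^2\nu_1^2}\Big)y_0=1+O(\lambda^{-1}),
\]
and $y\to(s+D|k|^2)^{-1}$. By dominated convergence, the Laplace transform in $\tau$ of $\Pc_\tau^\lambda b$ converges in $L^2$, for every $s>0$, to that of the claimed limit.

Now apply \eqref{equi} to $\Pc^\lambda$. As $\lambda\to\infty$ its right side converges to
\[
C\int dk\,dv\,|b|^2\int\frac{d\theta}{2\pi}\,\varrho\,\frac{D|k|^2}{s+D|k|^2},
\]
which vanishes as $s\to\infty$. So the functions $\tau\mapsto\langle b',\Pc_\tau^\lambda b\rangle$, $b'\in L^2$, are bounded and asymptotically equicontinuous. Convergence of their Laplace transforms then implies pointwise convergence.
\end{proof}

We can now conclude. By unitarity and density we may assume $\hat\varphi\in C_c^\infty(\R^2\setminus\{0\})$. Since the limit in \eqref{diff} is a probability measure, we may also assume $J=\int\hat J(k)e^{ik\cdot x}dk$ with $\hat J\in C_c^\infty$. Let $c\in C_c^\infty(\R^2\setminus\{0\})$ be radial, with values in $[0,1]$ and equal to $1$ on $\supp\hat\varphi$. Put $t=\lambda^2\tau$.

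For $k=0$ we have $\Pc_tc=c$ and $\Pc_tc^2=c^2$. Hence \eqref{mode} gives $\EE\|(1-\Op(c))\psi(t)\|^2\to0$. Thus the left side of \eqref{diff} may be replaced by $\int J(x/\lambda)c(v)\,f_\ep(t)$. We apply \eqref{mode} again, with wave vectors $k/\lambda$. The microscopic Wigner function of $\varphi$ is a Schwartz function, so
\[
\langle\psi_0,\Op(e^{ik\cdot x/\lambda}c_t)\psi_0\rangle=\int|\hat\varphi|^2c_t\,dv+O\big(\ep\,(1+t)^{C_0}\big).
\]
If $\kappa'$ is small, the left side of \eqref{diff} therefore differs from $\int|\hat\varphi(v)|^2\,\Pc_\tau^\lambda(\hat Jc)\,dk\,dv$ by a term which vanishes in mean square. Proposition \ref{p:diff} identifies the limit. \qed

\section{Proof of Proposition \ref{p:lap}}\label{s:lap}

We write
\[
h=H_\ep/\ep=h_0+W,\qquad W=\ep^{-1/2}V(x/\ep),\qquad G(z)=(h-z)^{-1}.
\]
The guiding centre $x_c=x+\Pi^\perp/B$ commutes with $\Pi$. Accordingly $L^2(\R^2)=\mathcal H_1\otimes\mathcal H_2$, where $\Pi$ acts irreducibly on $\mathcal H_1$ and $x_c$ on $\mathcal H_2$. On $\mathcal H_1$, $h_0$ is a harmonic oscillator with eigenvectors $|n\rangle$ and eigenvalues $\omega_n=B(n+\frac12)$. We put $E_n=\ep\omega_n$. We denote by $\op$ the Weyl quantization on $\mathcal H_1$, so that $\op(e^{i\xi\cdot v})=e^{i\xi\cdot\Pi}$; its Planck constant is $\ep B$.

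The magnetic translations $\tau_a$ act on $\mathcal H_2$ only. Conjugation by $\tau_a$ translates the potential. It multiplies by a phase every operator of the form $Z\otimes e^{ik\cdot x_c}$, and we call such operators \emph{covariant}. Examples are $A$ and the functions of $h_0$.

The contraction of two potentials, formally $\EE[WZW]$, is
\[
\Sc(Z)=\ep^{-1}\int\hat R(q)\,e^{iq\cdot x/\ep}Z\,e^{-iq\cdot x/\ep}\,dq .
\]
On symbols it acts as convolution in $v$ with $\ep^{-1}\hat R$. By rotation invariance it maps the function of $h_0$ with eigenvalues $\mu_m$ to the one with eigenvalues $\sum_mS_{nm}\mu_m$. The coefficients $S_{nm}$ are studied in Lemma \ref{lB}.

For $E\in I$ we introduce the weight
\[
Q=\big(K+|h_0-E/\ep|\big)^{-1/2},
\]
with eigenvalues $Q_n$. Since $0\le S_{nm}\le C$ and $\sum_mS_{nm}=R(0)/\ep$, we have $\|\Sc(Q^2)\|\le C\log(1/\ep)$. By the Cauchy--Schwarz inequality,
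\begin{equation}\label{SQ}
\|\Sc(QZQ)\|\le C\log(1/\ep)\,\|Z\| .
\end{equation}
We write $Z=O_Q(\delta)$ if $|\langle\phi,Z\psi\rangle|\lesssim\delta\,\|Q\phi\|\,\|Q\psi\|$ for all $\phi,\psi$. We call $z$ \emph{admissible} if $|z-E/\ep|\le CK$ and $|\Im z|\ge K^{-1}$.

All the probabilistic input is contained in the next statement, which is proved in Section \ref{s:path}.

\begin{proposition}\label{p:path}
Let $G_1,G_2$ be resolvents at admissible points, and $\mathring G_j=G_j-\EE G_j$. Let $Z$ be deterministic and covariant, with $\|QZQ^{-1}\|\lesssim1$. Then:
\begin{itemize}
\item[i)] $\EE\|Q^{-1}G_1\psi\|^2\lesssim\|Q\psi\|^2$;
\item[ii)] the operators $Q^2\,\EE[\Sc(\mathring G_1)G_1]$, $\EE[G_1\Sc(\mathring G_1Z)G_2]$ and $\EE[G_1Z\Sc(\mathring G_2)G_2]$ are $O_Q(\ep^{1/16})$;
\item[iii)] $\operatorname{Var}\langle\phi,G_1AG_2\psi\rangle\lesssim\ep^{1/16}\|Q\phi\|^2\|Q\psi\|^2$.
\end{itemize}
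\end{proposition}

By i), $\EE G_1=O_Q(1)$, and for every bounded deterministic $Z$
\begin{equation}\label{apriori}
\EE[G_1ZG_2]=O_Q\big(\|QZQ\|\big).
\end{equation}
Below we use two identities obtained by Gaussian integration by parts, \eqref{ibp1} and \eqref{ibp2}. They hold for the truncated potentials of Section \ref{s:path}, and they pass to the limit as explained there.

\subsection{The averaged resolvent}
Let
\[
\nu(E,E')=\int R(\xi)\,J_0\big(|\xi|\sqrt{2E}\big)J_0\big(|\xi|\sqrt{2E'}\big)\,d\xi,\qquad
\Delta(E)=\frac1{2\pi}\,\pv\int_0^\infty\frac{\nu(E,E')}{E'-E}\,dE' .
\]
The first function is $(2\pi)^2$ times the mean of $\hat R(v-v')$ over $|v|^2=2E$ and $|v'|^2=2E'$. It is nonnegative, smooth and rapidly decreasing in $E'$, and $\nu(E,E)=\nu(E)$.

For $\Im w>0$, the number $\gamma=-i\tan(\pi w/B)$ is characterized by $\frac{\gamma-1}{\gamma+1}=-e^{iT_Lw}$, and it has positive real part. Hence, by Lemma \ref{lA}, for $\Im z>0$ the equation
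\begin{equation}\label{scba}
w=z+\Delta(E)+\tfrac12\nu(E)\tan(\pi w/B)
\end{equation}
has exactly one solution in the upper half plane, namely
\[
w(z)=z+\Delta(E)+\tfrac i2\,\nu(E)\,\gamma\big(-e^{iT_L(z+\Delta(E))}\big).
\]
Equation \eqref{scba} is the self-consistent Born approximation. We set $w(\bar z)=\overline{w(z)}$.

\begin{lemma}\label{l:one}
For admissible $z$ let $M=(h_0-w(z))^{-1}$ and $\sigma=w(z)-z$. Then
\[
\EE G(z)-M=O_Q(\ep^{1/16}),\qquad \big\|Q\big(\Sc(\EE G(z))-\sigma\big)Q\big\|\lesssim\ep^{1/16}.
\]
\end{lemma}

\begin{proof}
We may assume $\Im z>0$. By translation and rotation invariance $\EE G$ is a function of $h_0$. Its eigenvalues $\mu_n$ satisfy $\Im\mu_n\ge0$ and $|\mu_n|\lesssim Q_n^2$. Let $\sigma_n=\sum_mS_{nm}\mu_m$; then $|\sigma_n|\lesssim1$. Integration by parts gives
\begin{equation}\label{ibp1}
(h_0-z)\,\EE G=1+\EE[\Sc(G)G].
\end{equation}
By Proposition \ref{p:path} ii), it follows that $(\omega_n-z-\sigma_n)\mu_n=1+O_*(\ep^{1/16})$.

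Put $\sigma_*=\frac B{2\pi}\sum_m\nu(E,E_m)\mu_m$ and $w_*=z+\sigma_*$. Then $|\sigma_*|\lesssim1$ and $\Im\sigma_*\ge0$, so $|\omega_n-w_*|^{-1}\lesssim Q_n^2$. If $|E_n-E|\le\ep^{1/2}$, then \eqref{Snm} gives $|\sigma_n-\sigma_*|\lesssim\ep^{1/2}$. Otherwise $Q_n^2\le\ep^{1/2}$. In both cases $Q_n^2|\sigma_n-\sigma_*|\lesssim\ep^{1/2}$, and therefore
\[
\big|\mu_n-(\omega_n-w_*)^{-1}\big|\lesssim\ep^{1/16}Q_n^2 .
\]
We insert this in the definition of $\sigma_*$ and use Lemma \ref{lC}. We find that $w_*$ solves \eqref{scba} with $z$ replaced by some $z'=z+O_*(\ep^{1/16})$. So $w_*=w(z')$, and $|w_*-w(z)|\lesssim\ep^{1/16}$ by Lemma \ref{lA}. Both claims follow.
\end{proof}

\subsection{The product of two resolvents}
Let $u\in\R$ with $E=\ep u\in I$, and consider the admissible points
\[
z_1=u-\Delta(E)-is/2,\qquad z_2=u-\Delta(E)+is/2 .
\]
Let $G_j,w_j,M_j,\sigma_j$ be the corresponding quantities. Define $\theta$ by $e^{i\theta}=-e^{iT_Lu}$, and $\zeta_1,\zeta_2$ as in \eqref{lap}. With $\nu,\gamma,\Gamma$ evaluated at the energy $E$, we have
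\begin{equation}\label{w12}
i(w_1-w_2)=s+\nu\Gamma,\qquad \tan\frac{\pi w_1}B=-i\gamma(\zeta_1),\qquad\tan\frac{\pi w_2}B=i\gamma(\zeta_2).
\end{equation}
Finally let
\[
y=(s-\GG)^{-1}c,\qquad Y=\Op(e^{ik\cdot x}y),
\]
where, inside $\GG$, $\Gamma$ is evaluated at $|v|^2/2$. The function $y$ is supported in the annulus. By \eqref{semi}, its derivatives are $\lesssim1$.

\begin{lemma}\label{l:two}
$\big\|\langle\phi,[G_1AG_2+i(YM_2-M_1Y)]\psi\rangle\big\|_{L^2(\PP)}\lesssim\ep^{1/32}\|Q\phi\|\,\|Q\psi\|$.
\end{lemma}

\begin{proof}
Set $\tilde A=i(w_1-w_2)Y-i[h_0,Y]$. Then $\|\tilde A\|\lesssim1$ and
\[
M_1\tilde AM_2=-i(YM_2-M_1Y).
\]
We first show that $\tilde A$ almost solves the ladder equation, namely
\begin{equation}\label{ladder}
\big\|Q\big(\tilde A-\Sc(M_1\tilde AM_2)-A\big)Q\big\|\lesssim\ep^{1/4}.
\end{equation}
We have $Y=\op(\tilde y)\otimes e^{ik\cdot x_c}$ with $\tilde y=e^{-ik\cdot v^\perp/B}y$. For a trace class operator $Z$ on $\mathcal H_1$, the trace formula shows that $\Sc(Z\otimes e^{ik\cdot x_c})$ has symbol
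\[
2\pi B\,e^{ik\cdot x}\,\Tr\big[\op(F_v)Z\big],\qquad F_v(v')=\hat R(v-v')\,e^{ik\cdot v'^\perp/B}.
\]
Both $\op(F_v)\op(\tilde y)$ and $\op(\tilde y)\op(F_v)$ have a symbol of the form $\hat R(v-\cdot)\,y+\ep\,r_v$. Here $r_v$ and its derivatives in $v$ have Schwartz seminorms $\lesssim1$, uniformly in $v$. Let $\Phi_v(E')$ be $(2\pi)^2$ times the mean of $\hat R(v-\cdot)\,y$ on the circle of energy $E'$. By \eqref{diag} and Lemma \ref{lC}, the symbols of $\Sc(YM_2)$ and $\Sc(M_1Y)$ are
\[
e^{ik\cdot x}\Big(\frac12\,\Phi_v(E)\tan\frac{\pi w_j}B+\frac1{2\pi}\,\pv\int_0^\infty\frac{\Phi_v(E')}{E'-E}\,dE'+O_*(\ep^{1/2})\Big)
\]
with $j=2$ and $j=1$ respectively. The same error bound holds for the derivatives in $v$. The principal values cancel in the difference. By \eqref{w12}, the operator in brackets in \eqref{ladder} is therefore $\Op(e^{ik\cdot x}r)+O_*(\ep^{1/2})$, where
\[
r=\big(s+\nu(E)\Gamma(E)-ik\cdot v-Bv^\perp\cdot\nabla_v\big)y-\Gamma(E)\,\Phi_v(E)-c .
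\]
On the circle $|v|^2=2E$ we have $\Phi_v(E)=(\LL+\nu)y$, so that $r=(s-\GG)y-c=0$ there. Dividing $r$ by $|v|^2/2-E$ we obtain
\[
\Op(e^{ik\cdot x}r)=(H_0-E)\,O_*(1)+O_*(\ep).
\]
Now split $Q$ according to whether $|H_0-E|\le\ep^{1/2}$ or not. On the second region $Q\le\ep^{1/4}$. This proves \eqref{ladder}.

Next we insert $G_2=M_2-M_2(W+\sigma_2)G_2$ and integrate by parts. With $Z=\tilde AM_2$ we get
\begin{equation}\label{ibp2}
\EE[G_1\tilde AG_2]=(\EE G_1)Z+\EE\big[G_1\Sc(G_1Z)G_2\big]+\EE\big[G_1Z\big(\Sc(G_2)-\sigma_2\big)G_2\big].
\end{equation}
Note that $\|QZQ^{-1}\|\le\|ZQ^{-2}\|\lesssim1$. By Proposition \ref{p:path} ii) we may replace the resolvents inside $\Sc$ by their expectations. By Lemma \ref{l:one}, \eqref{SQ} and \eqref{apriori} we may then replace $\EE G_1$ by $M_1$ and drop the last term. Each step costs $O_Q(\ep^{1/16})$. Hence
\[
\EE\big[G_1\big(\tilde A-\Sc(M_1\tilde AM_2)\big)G_2\big]=M_1\tilde AM_2+O_Q(\ep^{1/16}).
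\]
By \eqref{ladder} and \eqref{apriori}, the left side is $\EE[G_1AG_2]+O_Q(\ep^{1/4})$. Proposition \ref{p:path} iii) controls the fluctuations and completes the proof.
\end{proof}

\subsection{Integration over the energy}
By Plancherel's theorem,
\[
\int_0^\infty e^{-st}\langle\phi,U(t)^*AU(t)\psi\rangle\,dt=\frac1{2\pi}\int\mathcal I(u')\,du',\qquad
\mathcal I(u')=\langle\phi,G(u'-is/2)\,A\,G(u'+is/2)\psi\rangle,
\]
and $\int\|G(u'+i\eta)\psi\|^2du'=\pi/\eta$.

Consider the set of those $u'$ for which $\ep u'$ is at a fixed positive distance from $\supp\chi_0$. On this set $\int\|\chi_0(H_\ep)G(u'+is/2)\psi\|^2du'\le C\ep$. Moreover, by Plancherel's theorem and \eqref{encut},
\[
\EE\int_\R\big\|A\big(1-\chi_0(H_\ep)\big)G(u'+is/2)\psi\big\|^2du'\lesssim\ep^{2/3}.
\]
So the integral of $|\mathcal I|$ over this set is $\lesssim\ep^{1/3}$ in $L^2(\PP)$. We may therefore substitute $u'=u-\Delta(\ep u)$, whose Jacobian is $1+O(\ep)$, and insert the factor $\chi(\ep u)$.

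We now apply Lemma \ref{l:two}. Its error is integrable, because
\begin{equation}\label{intQ}
\Big\|\int_{\ep u\in I}\big(K+|h_0-u|\big)^{-1}du\Big\|\le C\log(1/\ep).
\end{equation}
It remains to prove that
\begin{equation}\label{mainterm}
\frac1{2\pi i}\int\chi(\ep u)\,(YM_2-M_1Y)\,du=\Op\big(e^{ik\cdot x}\hat c(s)\big)+O_*(\ep^{1/2}).
\end{equation}

Write $u=u_0+\omega_j$ with $|u_0|\le B/2$. Then $\theta=T_Lu_0$, so $Y$ depends on $u_0$ only. Also $w_2=\omega_j+\tilde w(\ep u)$, where $\tilde w(E)=u_0+\frac i2(s+\nu\gamma(\zeta_2))$ with $\nu$ and $\gamma$ evaluated at $E$. We sum over $j$ at fixed $u_0$. The sums $\sum_j\chi(\ep u)M_2$ and $\sum_j\chi(\ep u)M_1$ have norm $\lesssim1$, and both $Y\chi_0(H_0)$ and $\chi_0(H_0)Y$ equal $Y+O_*(\ep)$. So only the levels $E_n\in\supp\chi_0$ matter.

For these levels we freeze the slow variable, at a cost $\lesssim\sum_j\ep(1+|n-j|)^{-1}\lesssim\ep$, and apply Lemma \ref{lC}:
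\begin{align*}
B\sum_j\frac{\chi(\ep u)}{\omega_n-\omega_j-\tilde w(\ep u)}
&=-B\sum_j\frac{\chi(E_j)}{\omega_j-(\omega_n-\tilde w(E_n))}+O_*(\ep)\\
&=i\pi\gamma(\zeta_2)-\pv\int\frac{\chi(E')}{E'-E_n}\,dE'+O_*(\ep^{1/2}).
\end{align*}
Here $\gamma$ is evaluated at $E_n$, and we used \eqref{w12} together with $2\omega_n\in B\mathbb Z$. The sum for $M_1$ is the same, with $-i\pi\gamma(\zeta_1)$ in place of $i\pi\gamma(\zeta_2)$.

After multiplication by $\chi_0(E_n)$, the main terms are smooth compactly supported functions of $E_n$. By \eqref{diag} they are the quantizations of the same functions of $|v|^2/2$, up to $O_*(\ep)$. They multiply $Y$ on the right and on the left respectively. The principal values cancel again, and the left side of \eqref{mainterm} becomes
\[
\int_{-\pi}^\pi\frac{d\theta}{2\pi}\,\Op\big(e^{ik\cdot x}\,\Gamma y\big)+O_*(\ep^{1/2}).
\]
By \eqref{lap} this is \eqref{mainterm}, and Proposition \ref{p:lap} is proved.

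\subsection{Control of the pathological terms: proof of Proposition \ref{p:path}}\label{s:path}

The potential is unbounded, and bounds in operator norm are not available. We truncate it and work with Schatten norms per unit area.

\medskip\noindent\textbf{Truncation.}
Let $\Theta\in C_c^\infty(\R^2)$ take values in $[0,1]$ and equal $1$ on $|x|\le2$. We replace $W$ by $W_\Lambda=\Theta(x/\Lambda)W$, keeping the same symbols for the resolvents. The field $W_\Lambda$ is bounded and has a uniformly convergent expansion $\sum_i\mathsf g_iW_i$ in independent standard Gaussians. Thus $\partial G/\partial\mathsf g_i=-GW_iG$, and $\Sc$ is replaced by
\[
\sum_iW_iZW_i=\Theta(x/\Lambda)\,\Sc(Z)\,\Theta(x/\Lambda).
\]

Let $\mathsf n=B/(2\pi\ep)$ be the degeneracy of a Landau level per unit area. With $\|\cdot\|_p$ the Schatten norm, set
\[
\tn Z_p^p=\frac{\EE\|Z\|_p^p}{\mathsf n\Lambda^2}.
\]
We write $Z\prec\delta$ if $Z=Z'+Z''$, where $\|Z'\|\le C\delta$ almost surely and $\tn{Z''}_p\le C_p\delta$ for all even $p\ge p_0$. The constants and $p_0$ must be independent of $\ep$ and of $\Lambda\ge\Lambda_0(\ep)$. By H\"older's inequality, $Z_1\prec\delta_1$ and $Z_2\prec\delta_2$ imply $Z_1Z_2\prec\delta_1\delta_2$.

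The orthogonality relations for Weyl operators give $\mathsf n\int|\tau_a\psi\rangle\langle\tau_a\psi|\,da\le1$ for a unit vector $\psi$. By Jensen's inequality, $\mathsf n\int\|Z\tau_a\psi\|^pda\le\|Z\|_p^p$ for $p\ge2$. Hence
\begin{equation}\label{avg}
Z\prec\delta\quad\Longrightarrow\quad\frac1{\pi\Lambda^2}\int_{|a|\le\Lambda}\EE\|Z\tau_a\psi\|^4\,da\le C\delta^4 .
\end{equation}

It suffices to prove the estimates of Propositions \ref{p:path} and \ref{p:cont} for the truncated model, with the vectors $\tau_a\phi,\tau_a\psi$, on average over $|a|\le\Lambda$. Indeed, each estimate then holds at some point $a_\Lambda$. By stationarity and covariance it holds for $\phi,\psi$ and the potential $\Theta((x+a_\Lambda)/\Lambda)W$, which agrees with $W$ on $|x|\le\Lambda$. As $\Lambda\to\infty$ these Hamiltonians converge almost surely to $h$ in the strong resolvent sense, since $C_c^\infty$ is a core. Bounded continuous functions of them converge strongly, and products, expectations and the truncated maps $\Sc$ preserve bounded strong convergence. So the estimates pass to the limit; for i) we use Fatou's lemma. The same limit justifies \eqref{ibp1} and \eqref{ibp2}.

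\medskip\noindent\textbf{A priori bounds.}
For $p\ge2$ we have
\begin{equation}\label{KSS}
\|f(x)\,g(h_0)\|_p^p\le\mathsf n\,\|f\|_{L^p}^p\sum_n|g(\omega_n)|^p .
\end{equation}
This is an equality for $p=2$, its analogue for $p=\infty$ is trivial, and the rest follows by interpolation. In particular $\tn{W_\Lambda Q}_p\le C_p\ep^{-1/2}$ for $p\ge4$. We write $\widetilde G=Q^{-1}GQ^{-1}$ and $G_0(z)=(h_0-z)^{-1}$.

\begin{lemma}\label{l:apr}
At $z_0=E/\ep+iK$ we have $\tn{Q^{-1}(G-G_0)Q^{-1}}_p\le C_pK^{-1/3}$ for all large even $p$. At every admissible point, $\widetilde G\prec K^2$.
\end{lemma}

\begin{proof}
Let $X=QW_\Lambda Q=\sum\mathsf g_iX_i$, where $X_i=QW_iQ$. By \eqref{SQ}, $\|\EE X^2\|\le CK^{-1}\log(1/\ep)$. The noncommutative Khintchine inequality \cite{Bu} states that $\EE\Tr X^{2p}\le(2p-1)!!\,\Tr(\EE X^2)^p$. Moreover $\Tr(\EE X^2)^2\le\EE\Tr X^4\le C\ep^{-2}\mathsf n\Lambda^2$. Therefore
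\[
\tn X_{2p}^{2p}\le C_p\,\ep^{-2}\big(K^{-1}\log(1/\ep)\big)^{p-2},
\]
and $\tn X_p\le C_pK^{-1/3}$ for large $p$.

At $z_0$ we have $G_0=QNQ$ with $\|N\|\le\sqrt2$. The resolvent expansion gives, for any $j_0\ge1$,
\[
\widetilde G-N=\sum_{j=1}^{2j_0-1}(-NX)^jN+(NX)^{j_0-1}N\,(QW_\Lambda)\,G\,(W_\Lambda Q)\,N(XN)^{j_0-1}.
\]
We fix $j_0$, depending on $\kappa_0$, such that $K^{-(2j_0-2)/3}\ep^{-1}\le K^{-1/3}$. H\"older's inequality then proves the first claim, and so $\widetilde G(z_0)\prec1$. For admissible $z$ we use
\[
G(z)=G(z_0)+(z-z_0)G(z_0)^2+(z-z_0)^2G(z_0)G(z)G(z_0),
\]
together with $|z-z_0|\le CK$, $\|Q\|^2\le K^{-1}$ and $\|G(z)\|\le K$.
\end{proof}

Together with \eqref{avg}, this proves i).

\medskip\noindent\textbf{Crossing contractions.}
For a family $(X_i)$ of self-adjoint Hilbert--Schmidt operators put
\[
\mathsf a^2=\Big\|\sum_iX_i^2\Big\|,\qquad \mathsf b=\sup_{\sum|\alpha_i|^2=1}\Big\|\sum_i\alpha_iX_i\Big\|_2 .
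\]
By duality, $\sum_i|\Tr(ZX_i)|^2\le\mathsf b^2\|Z\|_2^2$. The next lemma comes from \cite{Tr} and \cite[Section 4]{BBvH}. We recall its proof.

\begin{lemma}\label{l:cross}
For two such families, and for $p^{-1}=p_1^{-1}+p_2^{-1}+p_3^{-1}\le1$,
\[
\Big\|\sum_{i,j}X_iZ_1X_j'Z_2X_iZ_3X_j'\Big\|_p\le\min\big(\mathsf a^2\mathsf a'^2,\;\mathsf a\,\mathsf b\,\mathsf a'\mathsf b'\big)\prod_{l=1}^3\|Z_l\|_{p_l}.
\]
\end{lemma}

\begin{proof}
It suffices to treat finite families. Call the sum $\mathcal C$. First let $\|Z_l\|\le1$, and let $\phi,\psi$ be unit vectors. We have
\[
\langle\phi,\mathcal C\psi\rangle=\sum_{i,j}\langle X_j'Z_1^*X_i\phi,\,Z_2X_iZ_3X_j'\psi\rangle ,
\]
which is at most $\mathsf a^2\mathsf a'^2$ in modulus by Cauchy--Schwarz. After an orthogonal change of the family, we may assume that the $X_j'$ are orthogonal in the Hilbert--Schmidt sense, with $\|X_j'\|_2\le\mathsf b'$. Let $(e_r)$ be an orthonormal basis and $T_r=\sum_j|X_j'\psi\rangle\langle X_j'e_r|$. Then
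\[
|\langle\phi,\mathcal C\psi\rangle|^2\le\mathsf a^2\sum_{i,r}|\Tr(X_iZ_3T_rZ_2)|^2\le\mathsf a^2\mathsf b^2\sum_r\|T_r\|_2^2
=\mathsf a^2\mathsf b^2\sum_j\|X_j'\psi\|^2\|X_j'\|_2^2\le(\mathsf a\,\mathsf b\,\mathsf a'\mathsf b')^2 .
\]
The form $\Tr(Z_0\mathcal C)$ is cyclic in $Z_0,\dots,Z_3$, up to exchanging the two families. So it obeys the stated bound whenever one argument is of trace class and the other three are bounded. Multilinear interpolation gives the general case.
\end{proof}

For our family $X_i=QW_iQ$ neither parameter is a power of $\ep$ small, because of forward scattering. We therefore split $V$ into independent parts with frequencies $|q|\le q_*$ and $|q|>q_*$, where $q_*=\ep^{1/8}$. This splits the family in two, with parameters $\mathsf a_<,\mathsf b_<$ and $\mathsf a_>,\mathsf b_>$. By \eqref{SQ}, $\mathsf a_>\lesssim1$.

\begin{lemma}\label{l:ab}
For large $\Lambda$ we have $\mathsf a_<^2\lesssim\ep^{1/16}$ and $\mathsf b_>^2\lesssim\ep^{1/16}$.
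\end{lemma}

\begin{proof}
Let $S^<_{nm}$ be the coefficients of the low frequency part, so that $\mathsf a_<^2\le\sup_n\sum_mS_{nm}^<Q_m^2$. We bound $\hat R\,1_{|q|\le q_*}$ by $Ce^{-|q|^2/2q_*^2}$. If $|E_m-E|\le E/2$, then \eqref{Sform}, \eqref{hilb} and $|J_0(r)|\le Cr^{-1/2}$ give
\[
S_{nm}^<\le Cq_*^2\int e^{-q_*^2|\xi|^2/2}\big(|\xi|^{-1/2}+\ep^2|\xi|^3\big)\,d\xi\le Cq_*^{1/2}.
\]
For the other $m$ we have $Q_m^2\le C\ep$, while $\sum_mS_{nm}^<\le Cq_*^2/\ep$. The first claim follows.

For the second, write $e^{iq\cdot x/\ep}=\mathsf D(q)\otimes e^{iq\cdot x_c/\ep}$. If $f=\int\tilde f(q)e^{iq\cdot x/\ep}dq$, the trace formula on $\mathcal H_2$ gives
\[
\|QfQ\|_2^2=2\pi B\ep\int|\tilde f(q)|^2\,\mathsf c(q)\,dq,\qquad
\mathsf c(q)=\sum_{n,m}Q_n^2Q_m^2\,|\langle m|\mathsf D(q)|n\rangle|^2\le C .
\]
For the high frequency family and $\sum|\alpha_i|^2=1$, we have $\sum\alpha_iW_i=\Theta(x/\Lambda)f$. Here $\tilde f$ is supported in $|q|\ge q_*$, and $\|\tilde f\|_{L^2}^2\le\ep^{-1}\|\hat R\|_\infty$. Multiplication by $\Theta(x/\Lambda)$ does not increase the $L^2$ norm. The fraction of this norm which it moves into $|q|<q_*/2$ vanishes as $\Lambda\to\infty$, uniformly in $f$. So it suffices to show that $\mathsf c(q)\lesssim\ep^{1/16}$ for $|q|\ge q_*/2$.

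Let $\mathcal N=\{n:|E_n-E|\le\ep^{1/4}\}$. We have $\sum_{n\in\mathcal N}Q_n^2\lesssim1$. Outside $\mathcal N$ we have $Q_n^2\le\ep^{3/4}$ and $\sum_{n\notin\mathcal N}Q_n^4\le C\ep^{3/4}$. Since the matrix $|\langle m|\mathsf D|n\rangle|^2$ is doubly stochastic, the terms with an index outside $\mathcal N$ contribute $O_*(\ep^{3/4})$.

Let $F(v)=\beta_0\big(\ep^{-1/4}(|v|^2/2-E)\big)$, where $\beta_0\in C_c^\infty(-2,2)$ is nonnegative and equals $1$ on $[-1,1]$. Then $\|F\|_{H^5}\le C\ep^{-5/4}$. The operator $\op(F)$ is diagonal, and by \eqref{diag} the projection on $\mathcal N$ is at most $\op(F)+C\ep^{1/4}$. Conjugation by $\mathsf D(q)$ translates $F$ by $q$. The circle $|v|^2=2E_n$, $n\in\mathcal N$, meets the support of the translate in a set of angles of measure at most $C(\ep^{1/4}/|q|)^{1/2}$. Using \eqref{diag} once more,
\[
\sum_{m\in\mathcal N}|\langle m|\mathsf D(q)|n\rangle|^2\le C\big(\ep^{1/4}/|q|\big)^{1/2}+C\ep^{1/4}\le C\ep^{1/16}\qquad(n\in\mathcal N).
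\]
This completes the proof.
\end{proof}

We apply Lemma \ref{l:cross} to the four pairs of subfamilies, and then H\"older's inequality. For random $Z_l\prec\delta_l$ we obtain
\begin{equation}\label{crossing}
\sum_{i,j}X_iZ_1X_jZ_2X_iZ_3X_j\prec K^C\ep^{1/16}\,\delta_1\delta_2\delta_3 .
\end{equation}

\medskip\noindent\textbf{Proof of ii) and iii).}
Let $\mathsf g^r=r\mathsf g+\sqrt{1-r^2}\,\mathsf g'$, where $\mathsf g'$ is an independent copy of $\mathsf g$. We use the Gaussian covariance identity
\[
\EE[F_1F_2]-\EE F_1\,\EE F_2=\int_0^1\sum_j\EE\big[\partial_jF_1(\mathsf g)\,(\partial_jF_2)(\mathsf g^r)\big]\,dr ,
\]
with $F_2$ the resolvent inside $\Sc$ and $F_1$ the remaining factors. A superscript $r$ denotes evaluation at $\mathsf g^r$, and $Z'=QZQ^{-1}$. The operator $\EE[G_1\Sc(\mathring G_1Z)G_2]$ becomes
\[
\int_0^1dr\;Q\,\EE\sum_{i,j}\Big[\widetilde G_1X_j\widetilde G_1X_i\widetilde G_1^rX_j\widetilde G_1^rZ'X_i\widetilde G_2
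+\widetilde G_1X_i\widetilde G_1^rX_j\widetilde G_1^rZ'X_i\widetilde G_2X_j\widetilde G_2\Big]Q .
\]
For $\EE[G_1Z\Sc(\mathring G_2)G_2]$ the bracket is
\[
\widetilde G_1X_j\widetilde G_1Z'X_i\widetilde G_2^rX_j\widetilde G_2^rX_i\widetilde G_2
+\widetilde G_1Z'X_i\widetilde G_2^rX_j\widetilde G_2^rX_i\widetilde G_2X_j\widetilde G_2 ,
\]
and for $Q^2\,\EE[\Sc(\mathring G_1)G_1]$ it is $X_i\widetilde G_1^rX_j\widetilde G_1^rX_i\widetilde G_1X_j\widetilde G_1$. In every term the indices $i$ and $j$ alternate. By Lemma \ref{l:apr} and \eqref{crossing}, each sum is $\prec K^C\ep^{1/16}$. Now \eqref{avg} gives ii).

For iii) we use the Gaussian Poincar\'e inequality. The derivative of $\langle\phi,G_1AG_2\psi\rangle$ in $\mathsf g_i$ is a sum of two terms $\langle Z_1Q\phi,X_iZ_2Q\psi\rangle$, where $Z_1,Z_2\prec K^C$ do not depend on $i$. For any vectors $\xi,\xi'$,
\[
\sum_i|\langle\xi,X_i\xi'\rangle|^2\le(\mathsf a_<^2+\mathsf b_>^2)\,\|\xi\|^2\|\xi'\|^2 .
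\]
Lemma \ref{l:ab}, Cauchy--Schwarz and \eqref{avg} complete the proof of Proposition \ref{p:path}.

\section{Proof of Proposition \ref{p:cont}}\label{s:cont}

We work in the truncated model of Section \ref{s:path}. Since $U(t)$ is unitary, by \eqref{avg} it suffices to show that
\begin{equation}\label{goal}
A\big(1-\chi_0(H_\ep)\big)\prec\ep^{1/3},\qquad U(t')^*AU(t')-A\prec K^{-1/4}.
\end{equation}
Write $P=\chi_0(H_0)$. By \eqref{diag} and the Weyl calculus, multiplying $A$ by $P$ on either side changes it by $O(\ep)$.

By \eqref{KSS}, $\tn{\ep W_\Lambda(H_0+i)^{-1}}_p\le C_p\ep^{1/2-1/p}$. The Helffer--Sj\"ostrand formula and the resolvent identity then give
\[
\chi_0(H_\ep)-P\prec\ep^{1/3}.
\]
This proves the first bound in \eqref{goal}. It also shows that $[P,U(t')]\prec\ep^{1/3}$.

Let $U_0$ be the free propagator. By Laplace inversion,
\[
P\big(U(t')-U_0(t')\big)P=\frac1{2\pi i}\int e^{-izt'}\,P\big(G(z)-G_0(z)\big)P\,du,\qquad z=u+iK,
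\]
where $|e^{-izt'}|\le e$. We split the integral in two parts.

If $\ep u\in I$, let $Q_u$ be the weight centred at $E=\ep u$. By Lemma \ref{l:apr}, $G-G_0=Q_uZ_uQ_u$ with $\tn{Z_u}_p\le C_pK^{-1/3}$. The map $(Z_u)\mapsto\int Q_uZ_uQ_u\,du$ sends bounded families to bounded operators with norm $C\log(1/\ep)$, by \eqref{intQ}. It sends integrable families of trace class operators to trace class operators with norm at most $1$. By interpolation, this part of the integral has $\tn\cdot_p$ norm at most $C_p\log(1/\ep)\,\ep^{-1/p}K^{-1/3}$.

If $\ep u\notin I$, we use
\[
G-G_0=-G_0W_\Lambda G_0+G_0W_\Lambda GW_\Lambda G_0 .
\]
On the range of $P$ we have $|G_0|\le C\ep(1+|\ep u|)^{-1}$. Moreover $\|G\|\le K^{-1}$, and $\tn{W_\Lambda P}_p\le C_p\ep^{-1/2-1/p}$ by \eqref{KSS}. So this part has norm at most $C_p\ep^{-1/p}(\ep^{1/2}+K^{-1})$.

Taking $p$ large we get $P(U(t')-U_0(t'))P\prec K^{-1/4}$. By the commutator bound, $P^2(U(t')-U_0(t'))\prec K^{-1/4}$, and hence
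\[
U(t')^*AU(t')-U_0(t')^*AU_0(t')\prec K^{-1/4}.
\]
Finally $\|U_0(t')^*AU_0(t')-A\|\le Ct'$, because $[h_0,A]$ is bounded. This proves \eqref{goal}. \qed

\appendix

\section{The memory coefficients}

The following facts are due to Biane \cite{Bi}. We put $\beta=\nu T_L$.

\begin{lemma}\label{lA}
For $\beta>0$ and $|\zeta|<1$, the equation
\[
\frac{\gamma-1}{\gamma+1}\,e^{\beta\gamma/2}=\zeta
\]
has exactly one solution with $\Re\gamma>0$. It is the function $\gamma(\zeta)$ of \eqref{gamma}. For $\beta$ in a compact subset of $(0,\infty)$, $\Re\gamma$ is bounded, and $\gamma$ and each of its derivatives in $(\beta,\zeta)$ are bounded by a power of $(1-|\zeta|)^{-1}$.
\end{lemma}

\begin{proof}
For $\xi=\frac{\gamma-1}{\gamma+1}$ in the unit disk, the equation reads $\xi=\zeta\exp\big(-\frac\beta2\frac{1+\xi}{1-\xi}\big)$. The right side has modulus at most $|\zeta|$. By Rouch\'e's theorem there is exactly one solution, which is simple, and $|\xi|\le|\zeta|$. Hence $\gamma$ is analytic and $|\gamma|\le2/(1-|\zeta|)$. By Lagrange inversion,
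\[
[\zeta^j]\gamma=\frac2j\,e^{-j\beta/2}\,[\xi^{j-1}]\,(1-\xi)^{-2}e^{-j\beta\xi/(1-\xi)}=2g_j ,
\]
where we used the generating function of the Laguerre polynomials. Differentiating the equation gives $\partial_\beta\gamma=-\frac12\gamma\,\zeta\partial_\zeta\gamma$, so all derivatives are controlled by Cauchy's estimates. If $\Re\gamma\ge2$, then $|\xi|\ge1/3$ and therefore $e^{\beta\Re\gamma/2}\le3$.
\end{proof}

In particular $\Re\gamma$ is a bounded positive harmonic function equal to $1$ at the origin. So its radial limit $\varrho$ exists almost everywhere and is a probability density, and $|g_j|\le1$.

\section{Landau levels}

Let $u_n(\xi)=\langle n|e^{i\xi\cdot\Pi}|n\rangle=e^{-\ep B|\xi|^2/4}L_n(\ep B|\xi|^2/2)$. For a function $F(v)$, let $\bar F(E)$ be its mean on the circle $|v|^2=2E$.

\begin{lemma}\label{lB}
For all $n$, all $\xi$ and all Schwartz functions $F$,
\begin{gather}
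\big|u_n(\xi)-J_0(|\xi|\sqrt{2E_n})\big|\le C\ep^2E_n^{-1/2}|\xi|^3,\label{hilb}\\
\big|\langle n|\op(F)|n\rangle-\bar F(E_n)\big|\le C\ep^2E_n^{-1/2}\|F\|_{H^5}.\label{diag}
\end{gather}
Moreover $0\le S_{nm}\le C$ and $\sum_mS_{nm}=R(0)/\ep$. For $E_n$ in a compact subset of $(0,\infty)$,
\begin{equation}\label{Snm}
\Big|S_{nm}-\frac B{2\pi}\,\nu(E_n,E_m)\Big|\le C\ep^2\big(E_m^{-1/2}+E_m^{-1/4}\big).
\end{equation}
\end{lemma}

\begin{proof}
As a function of $r=|\xi|$, $u_n$ satisfies $|u_n|\le1$ and Laguerre's equation
\[
u''+\frac{u'}r+2E_nu=\frac{\ep^2B^2r^2}4\,u .
\]
The Bessel function solves the same equation with zero right side and the same data at $r=0$. For the difference $d$ we get $\frac d{dr}(d'^2+2E_nd^2)^{1/2}\le\ep^2B^2r^2/4$, which proves \eqref{hilb}. Writing $F$ as a Fourier integral gives \eqref{diag}, since $\int|\xi|^3|\hat F|\,d\xi\le C\|F\|_{H^5}$.

With $\mathsf D(q)$ as in Lemma \ref{l:ab}, the trace formula gives
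\begin{equation}\label{Sform}
S_{nm}=\ep^{-1}\int\hat R(q)\,|\langle n|\mathsf D(q)|m\rangle|^2dq=\frac B{2\pi}\int R(\xi)\,u_n(\xi)\,u_m(\xi)\,d\xi .
\end{equation}
The first expression yields the positivity and the sum rule, and the second the upper bound. Inserting \eqref{hilb} twice and using $|J_0(r)|\le Cr^{-1/2}$, we obtain \eqref{Snm}.
\end{proof}

\begin{lemma}\label{lC}
Let $|\Phi^{(j)}(E')|\le(1+E')^{-2}$ on $[0,\infty)$ for $j\le2$. Let $E\in I$, $|w-E/\ep|\le\ep^{-1/8}$ and $|\Im w|\ge\ep^{1/8}$. Then
\[
B\sum_{m\ge0}\frac{\Phi(E_m)}{\omega_m-w}=\pi\,\Phi(E)\tan\frac{\pi w}B+\pv\int_0^\infty\frac{\Phi(E')}{E'-E}\,dE'+O(\ep^{1/2}).
\]
\end{lemma}

\begin{proof}
For the indicator function of $[E/2,3E/2]$ this is the partial fraction expansion of the tangent. Indeed the omitted terms, paired symmetrically, sum to $O(\ep^{7/8})$. After subtracting $\Phi(E)$ times this function, we may assume that $\Psi(E')=\Phi(E')/(E'-E)$ is bounded, has bounded variation and is $O(E'^{-3})$ at infinity. Then
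\[
\frac{\Phi(E_m)}{\omega_m-w}=\ep\,\Psi(E_m)\Big(1+\frac{w-E/\ep}{\omega_m-w}\Big).
\]
The first term gives a Riemann sum of step $\ep B$, with error $O(\ep)$. The second contributes $O(\ep^{3/4})$.
\end{proof}

\end{document}
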